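\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{Definition}{Definition}
\newtheorem{Example}{Example}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}
\newtheorem{Theorem}{Theorem}
\newtheorem{Remark}{Remark}
\newtheorem{Conjecture}{Conjecture}

\newcommand{\cl}{\operatorname{cl}}
\newcommand{\ri}{\operatorname{ri}}
\newcommand{\dir}{\operatorname{dir}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\sym}[1]{{\cal S}^{#1}}
\newcommand{\psd}[1]{{\cal S}_+^{#1}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\pf}[1]{\medskip\noindent{\bf Proof #1}\ }

\title{\Large On the complexity of feasibility and closedness\\ over the semidefinite cone}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The semidefinite cone is nice, and facial reduction gives short certificates for both answers to three basic questions about it: is a linear matrix inequality feasible, does Slater's condition hold, and is a given linear image of the cone closed? Whether feasibility can be decided in polynomial time in the real number model has been open since the 1990s.

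We prove that in the Blum--Shub--Smale model none of the three questions can be decided in polynomial time, provided that factoring the product of two random primes is hard. Under the $\tau$-conjecture of Shub and Smale, the complexity of feasibility for matrices of order $n$ is $2^{n^{2-o(1)}}$, so the algorithm of Porkolab and Khachiyan is essentially optimal.

With no unproved hypothesis, we construct strictly feasible linear matrix inequalities of order $n$, with integer entries bounded by $n$, in which every solution needs $2^{\Omega(n^2)}$ bits. This matches the upper bound; Khachiyan's example gives $2^{\Omega(n)}$.

\medskip
MSC2020 subject classification: Primary, 90C22, 68Q17; Secondary, 90C60, 52A20
\end{abstract}

\section{Introduction}

Much of conic optimization rests on the hope that a cone with a good facial structure behaves like the nonnegative orthant. One precise form of a good facial structure is niceness: a closed convex cone $K$ is {\em nice} if $K^*+F^\perp$ is closed for each of its faces $F$. Pataki \cite{Pataki:13} showed that nice cones are facially exposed. The converse, which he conjectured, was refuted by Roshchina \cite{Roshchina}, and related properties were compared in \cite{RT,LRS}.

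Niceness is studied mainly for the certificates that it provides. It simplifies the facial reduction algorithm of Borwein and Wolkowicz \cite{BW}, and it yields a criterion for the closedness of a linear image. To state the criterion, write $\dir(x,K)$ for the set of those $y$ with $x+\epsilon y\in K$ for some $\epsilon>0$, and ${\cal R}(M)$ for the range of a linear map $M$.

\begin{Theorem}[{\cite[Theorem 1.1]{Pataki:07}}]\label{thm-closed}
If $K$ is nice and $x\in\ri(K\cap{\cal R}(M))$, then $M^*K^*$ is closed exactly when ${\cal R}(M)$ is disjoint from $\cl\dir(x,K)\setminus\dir(x,K)$. \qed
\end{Theorem}

The most important nonpolyhedral nice cone is the cone $\psd{n}$ of positive semidefinite matrices. Given symmetric matrices $A_0,\dots,A_m$ of order $n$, consider the following problems.
\begin{itemize}
\item[(F)] {\em Feasibility:} is there an $x\in\RR^m$ with $A_0+\sum_{i=1}^m x_iA_i\succeq0$?
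\item[(S)] {\em Slater's condition:} is there a $Y\succ0$ with $A_i\bullet Y=0$ for all $i$?
\item[(C)] {\em Closedness:} is the set $\{\,(A_0\bullet Y,\dots,A_m\bullet Y)\mid Y\succeq0\,\}$ closed?
\end{itemize}
In the real number model of Blum, Shub and Smale \cite{BCSS}, all three are in $\mathrm{NP}\cap\mathrm{coNP}$. For (F) this is Ramana's theorem \cite{Ramana}, for (S) it is the classical theorem of the alternative, and for (C) it is proved in \cite{Pataki:17} from Theorem \ref{thm-closed}. Further exact duals are given in \cite{LiuPataki,Hu}.

Such good characterizations are usually taken as a sign that a polynomial algorithm exists. Yet the best bound for (F) is essentially still the one of Porkolab and Khachiyan \cite{PK}, namely $m\,n^{O(\min\{m,n^2\})}$ arithmetic operations. Whether a polynomial number suffices is the semidefinite counterpart of Smale's ninth problem \cite{Smale}, and was left open in \cite{Ramana,PK}.

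This paper answers the question negatively, under standard hypotheses. We prove three results.
\begin{enumerate}
\item If the product of two random primes is hard to factor, then none of (F), (S) and (C) has a polynomial algorithm in the real number model. In particular, none has a strongly polynomial algorithm. This holds already for products of second order cones.
\item If the $\tau$-conjecture of Shub and Smale \cite{ShubSmale} is true, then each problem needs $2^{\min\{m,n^2\}^{1-o(1)}}$ operations, and $n^{\Omega(m)}$ operations when $m\le n^{1-\delta}$. Thus the exponent of Porkolab and Khachiyan is essentially optimal.
\item Unconditionally, there are strictly feasible instances of (F) with small integer data, all of whose solutions have norm $2^{2^{\Omega(n^2)}}$. This is best possible. Khachiyan's example and its generalizations \cite{PK,PT} give $2^{2^{\Omega(n)}}$.
\end{enumerate}
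An unconditional proof of the first result would separate P from NP over the reals. The first two results count the operations $+,-,\times,\div$ and comparisons. They do not settle the question in the Turing model, where the number of operations may grow with the bit length of the data. In that model (F) is at least as hard as comparing numbers given by arithmetic circuits \cite{TV}, and lies in the counting hierarchy \cite{Meiburg}. Square roots are discussed in Remark \ref{rem-sqrt}.

The idea is as follows. An exact algorithm must compute a polynomial that vanishes on the wall between the feasible and the infeasible instances. Convexity singles out one real sheet of this wall, but the polynomial also vanishes on all conjugate sheets. We build walls with exponentially many conjugate sheets, which all become hyperplanes after a substitution. A fast algorithm then gives a short program for a polynomial with exponentially many integer roots.

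Several ingredients are borrowed. Extracting a polynomial with many integer roots from a machine is the method of Shub and Smale \cite{ShubSmale}, who applied it to Hilbert's Nullstellensatz over $\mathbb C$. The link to factoring goes back to Shamir \cite{Shamir} and Lipton \cite{Lipton}. The algebraic degree of semidefinite programming is known to be large \cite{NRS}, but degree alone gives no superpolynomial bound, because of repeated squaring. Sums of square roots are a familiar test case; for integer data they can be compared with a number of operations polynomial in the bit length \cite{Tiwari}. Finally, the exponent $n^2$ comes from finding many independent products inside one matrix product, in the manner of Ruzsa and Szemer\'edi \cite{RS} and Strassen \cite{Strassen}.

Section \ref{sect-prelim} fixes the model and the hypotheses, and introduces the matrix inequality that we use throughout. Section \ref{sect-lower} contains the lower bounds on the number of operations, and Section \ref{sect-size} the bound on the size of solutions.

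\section{Preliminaries}\label{sect-prelim}

We write $\sym{n}$ for the symmetric matrices of order $n$, with inner product $X\bullet Y=\tr(XY)$, and $[r]$ for $\{1,\dots,r\}$. An {\em LMI} is a linear matrix inequality as in (F).

A {\em machine} is a machine over the reals in the sense of \cite{BCSS}. It has finitely many real constants, and performs $+,-,\times,\div$ and sign tests at unit cost. We make two relaxations, both of which strengthen the lower bounds. First, the machine has to work only on rational inputs. Second, it may guess bits, as in \cite{CM}; it then answers ``yes'' if some sequence of guesses leads to acceptance within its time bound.

For a polynomial $f$ with integer coefficients, $\tau(f)$ is the least number of additions, subtractions and multiplications that produce $f$ from $1$ and the variables. We have $\deg f\le2^{\tau(f)}$, and $\tau(a)\le2\log_2a$ for a positive integer $a$. We use the following hypotheses, one at a time.
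\begin{itemize}
\item {\em Factoring is hard.} Let $p$ and $p'$ be independent, uniformly random primes below $2^b$. No family of Boolean circuits of size polynomial in $b$ finds a proper factor of $pp'$ with probability at least $1/4$ for infinitely many $b$.
\item {\em Factorials are ultimately hard} \cite{ShubSmale}. There are no nonzero integers $a_j$ such that $\tau(a_j\,j!)$ is bounded by a polynomial in $\log j$.
\item {\em The $\tau$-conjecture} \cite{ShubSmale}, which is the fourth problem in \cite{Smale}. There is a constant $c$ such that every nonzero $g\in\ZZ[t]$ has at most $(1+\tau(g))^c$ distinct integer roots.
\end{itemize}

The next proposition lets us treat the three problems together.

\begin{Definition}
The list $A_0,\dots,A_m$, and its LMI, are {\em regular} if $\sum_{i=0}^m x_iA_i\succeq0$ and $x_0\le0$ imply $x_0=\dots=x_m=0$.
\end{Definition}

\begin{Proposition}\label{prop-three}
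Let $A_0,\dots,A_m$ be regular. Define matrices of order $n+2$ by
\[
\hat A_i=\diag(A_i,\tr A_i,0)\quad(i=0,\dots,m),\qquad
\hat A_{m+1}=e_{n+1}e_{n+2}^T+e_{n+2}e_{n+1}^T .
\]
Then the following statements are equivalent:
\begin{enumerate}
\item the answer to {\rm(F)} for $A_0,\dots,A_m$ is ``no'';
\item the answer to {\rm(S)} for $A_0,\dots,A_m$ is ``yes'';
\item the answer to {\rm(C)} for $\hat A_0,\dots,\hat A_{m+1}$ is ``yes''.
\end{enumerate}
\end{Proposition}

\pf{}Let $L$ and $\hat L$ be the linear spans of the two lists. We show that each statement is equivalent to $L\cap\psd{n}=\{0\}$. For (1) this follows from regularity, and for (2) it is the theorem of the alternative.

For (3) we use Theorem \ref{thm-closed} with $K=\psd{n+2}$ and $Mx=\sum_ix_i\hat A_i$. If $L\cap\psd{n}=\{0\}$, then $\hat L\cap K=\{0\}$. Since $\dir(0,K)=K$ is closed, so is $M^*K^*$. Otherwise a point of $\ri(\hat L\cap K)$ has the form $Z=\diag(X,\tr X,0)$ with $\tr X>0$. Then $\hat A_{m+1}\notin\dir(Z,K)$, while $\hat A_{m+1}+\eta\, e_{n+2}e_{n+2}^T\in\dir(Z,K)$ for all $\eta>0$. Hence $M^*K^*$ is not closed. \qed

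\medskip
We now define the matrix inequality behind the exponent $n^2$. Let $z=(z_{ac})$ be a vector indexed by $[r]^2$. Let $G(z)$ be the $2r\times2r$ matrix with
\[
G(z)_{a+c,\,a}=G(z)_{a+c,\,r+c}=z_{ac}\qquad(a,c\in[r]),
\]
and zeros elsewhere. For $W\in\sym{2r}$ and $j=(a,c)$ we write $W[j]$ for the entry $W_{a,r+c}$. Multiplying out gives $\tr G(z)^TG(z)=2\|z\|^2$, and
\begin{equation}\label{eq-q}
q_j(z):=\bigl(G(z)^TG(z)\bigr)[j]=\sum_d z_{a,c+d}\,z_{a+d,c},
\end{equation}
where $d$ runs over the integers with $a+d,\,c+d\in[r]$. The inequality is
\begin{equation}\label{eq-lmi}
\begin{pmatrix}I&G(z)\\G(z)^T&W\end{pmatrix}\succeq0,\qquad\text{equivalently,}\qquad W\succeq G(z)^TG(z).
\end{equation}
It has order $4r$, and it relaxes all $r^2$ nonconvex equations $W[j]=q_j(z)$ at once. The next proposition will show that the relaxation is exact when the Lagrange multipliers are small.

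\begin{Proposition}\label{prop-mult}
Let $\mu\in\RR^{[r]^2}$ satisfy $\max_j|\mu_j|\le2/r$. Then the function
\[
Q_\mu(z)=2\|z\|^2+\sum_j\mu_jq_j(z)
\]
is convex, and \eqref{eq-lmi} implies $\ \tr W+\sum_j\mu_jW[j]\ge Q_\mu(z)$.
\end{Proposition}

\pf{}As an $r\times r$ matrix, $\mu$ has spectral norm at most $2$. Hence
\[
Y=\begin{pmatrix}I&\mu/2\\\mu^T/2&I\end{pmatrix}\succeq0 .
\]
Both claims follow from $Q_\mu(z)=Y\bullet G(z)^TG(z)$ and $\tr W+\sum_j\mu_jW[j]=Y\bullet W$. \qed

\medskip
A set $S\subseteq[r]^2$ is {\em corner-free} if it contains no triple $(a,c),(a,c+d),(a+d,c)$ with $d\ne0$. For such a set, \eqref{eq-q} gives
\begin{equation}\label{eq-square}
q_j(z)=z_j^2\qquad\text{whenever $j\in S$ and $z$ is supported on $S$.}
\end{equation}
By Behrend's theorem \cite{Behrend}, there is a set $D\subseteq[\lfloor r/2\rfloor]$ of size $re^{-O(\sqrt{\log r})}$ with no three-term arithmetic progression. The set $S=\{(a,c)\mid c-a\in D\}$ is then corner-free, and
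\begin{equation}\label{eq-behrend}
|S|\ge r^2e^{-O(\sqrt{\log r})}.
\end{equation}

\begin{Example}\label{ex1}{\rm
For $r=2$ we have
\[
G(z)=\begin{pmatrix}0&0&0&0\\z_{11}&0&z_{11}&0\\z_{12}&z_{21}&z_{21}&z_{12}\\0&z_{22}&0&z_{22}\end{pmatrix},\qquad
\begin{array}{ll}q_{11}=z_{11}^2+z_{12}z_{21},&q_{12}=z_{12}^2,\\[3pt]
q_{22}=z_{22}^2+z_{12}z_{21},&q_{21}=z_{21}^2.\end{array}
\]
The set $S=\{(1,1),(1,2),(2,2)\}$ is corner-free, and setting $z_{21}=0$ leaves three independent squares.}
\end{Example}

\section{Lower bounds, and connections to integer roots}\label{sect-lower}

In this section we fix the following.
\begin{center}
\framebox{\parbox{0.85\textwidth}{\centering A machine solves one of (F), (S), (C). It takes at most $T(m,n)$ steps\\ on lists of at most $m+1$ matrices of order at most $n$.}}
\end{center}
The constants in the $O$-notation may depend on the machine.

Lemma \ref{lem-wall} extracts a polynomial from the machine, and Propositions \ref{prop-hermite} and \ref{prop-roots} supply the instances to which we apply it. The outcome is Theorem \ref{thm-transfer}, which uses no hypothesis. The lower bounds follow in Theorem \ref{thm-main}.

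In the lemma, the correct answer changes at $t=\ell(y)$, where $\ell$ is linear. The machine does not see $y$, however. It sees only $\varphi(y)$, which is invariant under many symmetries.

\begin{Lemma}\label{lem-wall}
Suppose we are given the following objects, all with integer coefficients:
\begin{itemize}
\item a polynomial map $\varphi:\RR^N\to\RR^N$, whose Jacobian is nonsingular on a nonempty open set $\Omega$;
\item a linear form $\ell$ on $\RR^N$;
\item a list ${\cal A}(u,t)$ of $m+1$ symmetric matrices of order $n$, whose entries are polynomials in $(u,t)\in\RR^N\times\RR$.
\end{itemize}
Assume that $\sigma$ additions, subtractions and multiplications suffice to compute $\varphi$ and all entries of $\cal A$. Assume also that, for $y\in\Omega$, the correct answer for ${\cal A}(\varphi(y),t)$ has one fixed value when $t<\ell(y)$, and the other value when $t>\ell(y)$.

Then there is a nonzero $F\in\ZZ[v,y,t]$, where $v$ is a tuple of $O(1)$ further variables, such that $\tau(F)=O(T(m,n)+\sigma)$ and
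\begin{equation}\label{eq-vanish}
F(v,y,\ell(\gamma y))\equiv0\qquad\text{for every linear map $\gamma$ with $\varphi\circ\gamma=\varphi$.}
\end{equation}
\end{Lemma}

\pf{}We first describe the constants of the machine. They generate a field $\mathbb Q(v)(\theta)$, where $v$ is a tuple of algebraically independent reals and $\theta$ is algebraic over $\mathbb Q(v)$, of degree $h$, say. After multiplying $\theta$ by a nonzero element of $\ZZ[v]$, we may assume that its monic minimal polynomial has coefficients in $\ZZ[v]$. Then $\Lambda=\ZZ[v][\theta]$ is a free $\ZZ[v]$-module with basis $1,\theta,\dots,\theta^{h-1}$, and each constant is a quotient of two elements of $\Lambda$.

Run the machine formally on ${\cal A}(u,t)$ for $T=T(m,n)$ steps, along each sequence of guesses and test outcomes. Store every number as a numerator and a denominator in $\Lambda[u,t]$, without cancelling. Each of these polynomials is computed with $O(T+\sigma)$ ring operations from $u$, $t$ and a fixed finite subset of $\Lambda$. Let $\cal P$ be the finite set of those that are nonzero. At any rational point $(u,t)$, the signs of the members of $\cal P$ determine the run of the machine for every sequence of guesses. Hence they determine its answer.

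We claim that some $f\in{\cal P}$ satisfies
\begin{equation}\label{eq-f}
f(\varphi(y),\ell(y))\equiv0 .
\end{equation}
If not, there is a $\bar y\in\Omega$ such that no member of $\cal P$ vanishes at $(\varphi(\bar y),\ell(\bar y))$. All of them then have constant sign in a neighborhood of this point. Since $\varphi$ is an open map on $\Omega$, the two sets
\[
\{(\varphi(y),t)\mid y\in\Omega,\ t<\ell(y)\},\qquad\{(\varphi(y),t)\mid y\in\Omega,\ t>\ell(y)\}
\]
are open. Both meet the neighborhood, so both meet it in rational points. The machine gives the same answer at these points, a contradiction.

Write $f=\sum_{i<h}f_i\theta^i$ with $f_i\in\ZZ[v,u,t]$. Computing in the basis $1,\dots,\theta^{h-1}$ costs only a constant factor, so $\tau(f_i)=O(T+\sigma)$. Each $f_i$ satisfies \eqref{eq-f} identically in $v$ and $y$. Choose a nonzero $f_i$, and put
\[
F(v,y,t)=f_i(v,\varphi(y),t).
\]
Then $F\ne0$, since $\varphi(\Omega)$ is open. Substituting $\gamma y$ for $y$ in \eqref{eq-f} gives \eqref{eq-vanish}. \qed

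\medskip
Our first family uses Hermite's matrices. Let $y\in\RR^{m\times d}$, and let $u=\varphi(y)$ list the $d$ elementary symmetric functions of each row of $y$. By Newton's identities, the power sums $s_{i,e}=\sum_{l=1}^dy_{il}^{\,e}$ with $0\le e<2d$ are integer polynomials in $u$. Define
\[
H_i=(s_{i,a+b})_{a,b=0}^{d-1},\qquad H_i'=(s_{i,a+b+1})_{a,b=0}^{d-1},
\]
and consider the block diagonal LMI
\begin{equation}\label{eq-hermite}
x_iH_i-H_i'\succeq0\quad(i\in[m]),\qquad t-\sum_{i=1}^mx_i\ge0,\qquad1\ge0 .
\end{equation}
It has $m$ variables and order $md+2$.

\begin{Proposition}\label{prop-hermite}
If $y_{i1}>\dots>y_{id}$ for all $i$, then \eqref{eq-hermite} is regular, and it is feasible iff $t\ge\sum_iy_{i1}$.
\end{Proposition}

\pf{}Let $V_i$ be the Vandermonde matrix of the $i$th row of $y$. It is invertible, and
\[
H_i=V_iV_i^T\succ0,\qquad H_i'=V_i\diag(y_{i1},\dots,y_{id})V_i^T .
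\]
So the $i$th block says that $x_i\ge y_{i1}$, which proves the second claim. In the homogenized system with $x_0\le0$, the last block forces $x_0=0$. The other blocks then give $x_i\ge0$ and $\sum_ix_i\le0$, so $x=0$. \qed

\medskip
The second family fits $r^{2-o(1)}$ square roots into an LMI of order $4r+1$. Let $S\subseteq[r]^2$ be corner-free, and let $u\in\RR^S$. Consider the system
\begin{equation}\label{eq-packed}
\begin{pmatrix}I&G(z)\\G(z)^T&W\end{pmatrix}\succeq0,\qquad
\tr W-4\sum_{j\in S}z_j\le2\sum_{j\in S}u_j-4t,
\end{equation}
in which we fix $z_j=0$ for $j\notin S$ and $W[j]=u_j$ for $j\in S$. The variables are the other entries of $z$ and $W$. There are $2r^2+r$ of them.

\begin{Proposition}\label{prop-roots}
The LMI \eqref{eq-packed} is regular. If $u_j=y_j^2$ with $1<y_j<1+1/r$ for all $j\in S$, then it is feasible iff $t\le\sum_{j\in S}y_j$.
\end{Proposition}

\pf{}In the homogenized system with $x_0\le0$, the block $x_0I$ forces $x_0=0$, and hence $G(z)=0$. Thus $z=0$, $W\succeq0$ and $\tr W\le0$, so $W=0$. This proves regularity.

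Put $\mu_j=2/y_j-2$ for $j\in S$, and $\mu_j=0$ otherwise, so that $|\mu_j|\le2/r$. Suppose $(z,W)$ satisfies the matrix inequality in \eqref{eq-packed}. By Proposition \ref{prop-mult} and \eqref{eq-square},
\[
\tr W-4\sum_{j\in S}z_j\ \ge\ \sum_{j\in S}\Bigl(\frac2{y_j}z_j^2-4z_j-\mu_jy_j^2\Bigr)
\ =\ \sum_{j\in S}\Bigl(\frac2{y_j}(z_j-y_j)^2+2u_j-4y_j\Bigr).
\]
So the left side is at least $2\sum u_j-4\sum y_j$. This value is attained at $z=y$ and $W=G(y)^TG(y)$, and the claim follows. \qed

\medskip
\noindent{\bf Example \ref{ex1} continued}\ \ Here \eqref{eq-packed} has order $9$. For the $u$ in Proposition \ref{prop-roots}, it is feasible iff $t\le\sqrt{u_{11}}+\sqrt{u_{12}}+\sqrt{u_{22}}$. The polynomial $F$ of Lemma \ref{lem-wall} is divisible by all eight forms $t\pm y_{11}\pm y_{12}\pm y_{22}$, although only one of them describes this part of the wall.

\begin{Theorem}\label{thm-transfer}
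The following statements hold.
\begin{enumerate}
\item For all $m,d\ge2$ there is a nonzero $g\in\ZZ[t]$ with at least $d^m$ distinct integer roots, and
\[
\tau(g)=O\bigl(md\,(T(m+1,\,md+4)+md^2)\bigr).
\]
\item For every nonempty corner-free $S\subseteq[r]^2$ there is a nonzero $g\in\ZZ[t]$ with at least $2^{|S|}$ distinct integer roots, and
\[
\tau(g)=O\bigl(r^2\,(T(2r^2+r+1,\,4r+3)+r^2)\bigr).
\]
\item For every $k\ge1$ there is a nonzero integer $M_k$ that is divisible by all primes below $2^k$, with
\[
\tau(M_k)=O\bigl(k\,(T(2k+3,\,4k+8)+k)\bigr).
\]
\end{enumerate}
\end{Theorem}

\pf{of (1) and (2)}We apply Lemma \ref{lem-wall} to \eqref{eq-hermite} and to \eqref{eq-packed}. If the machine solves (C), we first extend the lists as in Proposition \ref{prop-three}; this adds one matrix, and increases the order by two. For $\Omega$ we take the open sets described in Propositions \ref{prop-hermite} and \ref{prop-roots}. By these two propositions and Proposition \ref{prop-three}, the correct answer changes at $t=\ell(y)$, with $\ell$ as follows.

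For \eqref{eq-hermite} we have $\ell(y)=\sum_iy_{i1}$, $N=md$ and $\sigma=O(md^2)$. The Jacobian determinant of $\varphi$ is, up to sign, a product of Vandermonde determinants. Permutations within the rows of $y$ preserve $\varphi$, and they produce $Z=d^m$ distinct forms $\ell(\gamma y)$.

For \eqref{eq-packed} we have $\varphi(y)=(y_j^2)_{j\in S}$, $\ell(y)=\sum_jy_j$, $N=|S|$ and $\sigma=O(r^2)$. Sign changes preserve $\varphi$, and they produce $Z=2^{|S|}$ distinct forms.

In either case let $F$ be the resulting polynomial, and let $s=\tau(F)$. By \eqref{eq-vanish}, $Z\le\deg F\le2^s$. View $F$ as a polynomial in $t$, and multiply one of its nonzero coefficients by all differences of two of the $Z$ forms. The product is a nonzero polynomial in $(v,y)$ of degree at most $2^{2s+1}$. So it is nonzero at some point $(\bar v,\bar y)$ with coordinates in $[2^{2s+2}]$. Each coordinate can be computed with $O(s)$ operations. Thus $g(t)=F(\bar v,\bar y,t)$ is nonzero, has at least $Z$ distinct integer roots, and satisfies $\tau(g)=O(Ns)$.

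\pf{of (3)}Take the polynomial $F$ for \eqref{eq-hermite} with $d=2$ and $m=2k+2$, and again let $s=\tau(F)$. It vanishes when $t$ equals any of the forms
\[
\ell_\epsilon(y)=\sum_{i=1}^my_{i,\epsilon_i},\qquad\epsilon\in\{1,2\}^m .
\]
Hence, at an integer point $(v,y,t)$, a prime $p$ divides $F(v,y,t)$ if it divides $t-\ell_\epsilon(y)$ for some $\epsilon$. Call $p$ {\em missed} if there is no such $\epsilon$.

Suppose first that $(y,t)$ is uniformly distributed modulo $p$. Any two of the forms $t-\ell_\epsilon(y)$ are linearly independent modulo $p$. So the $2^m$ events $p\mid t-\ell_\epsilon(y)$ are pairwise independent, and each has probability $1/p$. By Chebyshev's inequality, $p$ is missed with probability at most $p/2^m$.

Now choose the coordinates of $(v,y,t)$ independently and uniformly from $[R]$, where
\[
R=4\bigl((2m+1)4^k+2^s\bigr).
\]
Modulo $p$, the distribution of $(y,t)$ is within $(2m+1)p/R$ of the uniform one in total variation. By the Schwartz--Zippel lemma, $F(v,y,t)=0$ with probability at most $2^s/R$. So the probability that $F$ vanishes, or that some prime below $2^k$ is missed, is at most
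\[
\frac{2^s}{R}+\frac{4^k}{2^m}+\frac{(2m+1)4^k}{R}=\frac12 .
\]
Let $M_k$ be the value of $F$ at a point where neither happens. Then $\tau(M_k)\le s+O(k\log R)$, which is the required bound. \qed

\begin{Theorem}\label{thm-main}
For every machine that solves {\rm(F)}, {\rm(S)} or {\rm(C)}, the following statements hold.
\begin{enumerate}
\item If factoring is hard, or if factorials are ultimately hard, then $T(m,n)$ is not bounded by a polynomial in $m$ and $n$.
\item If the $\tau$-conjecture is true, then for all large $k=\min\{m,n^2\}$,
\[
\log_2T(m,n)\ \ge\ k\,e^{-O(\sqrt{\log k})}.
\]
Moreover, for every $\delta\in(0,1)$ there are $c_\delta>0$ and $m_\delta$ such that
\[
T(m,n)\ge n^{c_\delta m}\qquad\text{whenever }\ m_\delta\le m\le n^{1-\delta}.
\]
\end{enumerate}
\end{Theorem}

\pf{of (1)}Suppose that $T$ is polynomially bounded. Then $\tau(M_k)$ is bounded by a polynomial in $k$. For $j<2^k$, the integer $M_k^{2^k}$ is a nonzero multiple of $j!$, and it costs $k$ further squarings. So factorials are not ultimately hard.

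To factor, fix a large $k$, and let $\rho(b)$ be the fraction of the primes below $2^b$ that divide $M_k$. We have $\rho(k)=1$, and $\rho(b)\to0$ as $b\to\infty$, since $M_k\ne0$. Let $b>k$ be the least integer with $\rho(b)\le1/2$. By the prime number theorem, at least a third of the primes below $2^b$ are below $2^{b-1}$. Hence $\rho(b)\ge\rho(b-1)/3\ge1/6$.

Let $p$ and $p'$ be independent random primes below $2^b$. Exactly one of them divides $M_k$ with probability
\[
2\rho(b)\bigl(1-\rho(b)\bigr)\ge\frac5{18}>\frac14 .
\]
In that case $\gcd(M_k,pp')$ is a proper factor of $pp'$. We find it by running the program for $M_k$ modulo $pp'$, and then Euclid's algorithm. Since $k<b$, this is done by a Boolean circuit of size polynomial in $b$. Letting $k$ grow gives infinitely many such $b$, so factoring is not hard.

\pf{of (2)}Let $r=\lfloor\sqrt k/5\rfloor$. For large $k$ we have $2r^2+r+1\le m$ and $4r+3\le n$. Take $S$ as in \eqref{eq-behrend}. Part (2) of Theorem \ref{thm-transfer} and the $\tau$-conjecture give
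\[
2^{|S|/c}=O\bigl(r^2(T(m,n)+r^2)\bigr),
\]
which proves the first bound.

For the second, apply part (1) of Theorem \ref{thm-transfer} with $m-1$ in place of $m$, and $d=\lfloor(n-4)/(m-1)\rfloor$. If $m_\delta$ is large, then so is $n$, and $d\ge n^{\delta/2}$. Hence
\[
n^{\delta(m-1)/(2c)}=O\bigl(n(T(m,n)+n^2)\bigr),
\]
and the claim follows after increasing $m_\delta$ if necessary. \qed

\begin{Remark}{\rm
In (F) we may discard linearly dependent matrices among $A_1,\dots,A_m$, and so assume $m\le n^2$. The problem then asks whether the quadratic system
\begin{equation}\label{eq-quadratic}
A_0+\sum_ix_iA_i=VV^T
\end{equation}
in at most $2n^2$ unknowns $(x,V)$ has a real solution. This can be decided with $2^{O(n^2)}$ operations \cite{Renegar}. So under the $\tau$-conjecture the complexity of (F) is $2^{n^{2-o(1)}}$ for $m=n^2$. By \cite{PK} it is $n^{\Theta(m)}$ for $m_\delta\le m\le n^{1-\delta}$. In particular, there is then no algorithm with $f(m)\,n^{O(1)}$ operations, in contrast with linear programming \cite{Megiddo}.}
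\end{Remark}

\begin{Remark}{\rm
The proof of part (1) of Theorem \ref{thm-main} uses only block diagonal matrices with blocks of order at most two. So it applies to second order cone programs.

Since the machine may guess bits, the theorem also excludes certificates that consist of polynomially many bits and are checked with polynomially many operations. Bases are certificates of this kind, for both feasibility and infeasibility of linear programs. Hence an oracle for linear programming does not help, and the real numbers in the certificates of \cite{Ramana,Pataki:17} cannot be replaced by combinatorial data.}
\end{Remark}

\begin{Remark}\label{rem-sqrt}{\rm
A machine that also takes $h$ square roots can be simulated by one that takes none, at the cost of a factor $2^{O(h)}$. To see this, store numerators and denominators recursively in the form $a+b\sqrt w$, and find the sign of such a number from the signs of $a$, $b$ and $a^2-b^2w$. So the first bound in part (2) of Theorem \ref{thm-main} survives $k^{1-\delta}$ square roots, for any fixed $\delta>0$. Our proof does not cover machines with unlimited root extraction, which solve the two families above easily.}
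\end{Remark}

\section{Is Khachiyan's example the worst one?}\label{sect-size}

Khachiyan's system $x_1\ge2$, $x_{i+1}\ge x_i^2$ spends one diagonal block on each squaring. As an LMI of order $n$, it forces solutions with $2^{\Theta(n)}$ bits. Pataki and Touzov \cite{PT} showed that similar hierarchies occur in general LMIs. Their length is a singularity degree, and so is at most $n$.

The known upper bound is much larger. A nonempty real algebraic set in $\RR^N$, defined by a quartic with $B$-bit integer coefficients, contains a point of norm at most $2^{B\,2^{O(N)}}$; see \cite{BasuRoy}. Applied to \eqref{eq-quadratic}, this shows that a feasible LMI of order $n$, whose entries are integers with polynomially many bits, has a solution of norm at most $2^{2^{O(n^2)}}$. We prove, with no hypothesis, that the upper bound is the correct one.

\begin{Theorem}\label{thm-size}
For every $r\ge2$ there is a strictly feasible LMI of order $8r+2$, with $O(r^2)$ variables and integer entries of absolute value at most $8r$, such that every solution has a coordinate that is at least $2^{2^{r^2}}$.
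\end{Theorem}

We first outline the construction. We use all $r^2$ forms $q_j$ to imitate a chain of squarings. The cross terms in \eqref{eq-q} no longer vanish, but in a suitable order they are negligible. Two chains that differ only in their last step give two semidefinite programs with extremely close optimal values. As in \cite{TV}, we compare these values by joining one program to the dual of the other.

\pf{}Let $k=r^2$ and $\delta=1/(8r)$. Order $[r]^2$ by decreasing first coordinate, breaking ties by increasing second coordinate, and identify it with $[k]$ in this order. The index $(a,c+d)$ comes after $(a,c)$ if $d>0$, and $(a+d,c)$ comes after $(a,c)$ if $d<0$. So by \eqref{eq-q},
\begin{equation}\label{eq-triangular}
q_j(z)=z_j^2+\bigl(\text{a sum of fewer than $r$ products $z_iz_l$ with $\max\{i,l\}>j$}\bigr).
\end{equation}
Also by \eqref{eq-q}, on $[0,\delta]^k$ the Jacobian $(\partial q_j/\partial z_i)$ is nonnegative, and all its row and column sums are at most $2r\delta=1/4$.

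\medskip\noindent{\em The two chains.}
For $e\in\{0,1\}$ put $\omega_1=\dots=\omega_{k-2}=1$ and $\omega_{k-1}=e$, and define
\[
\Phi_e(z)=\bigl(\delta,\ \omega_1q_1(z),\ \dots,\ \omega_{k-1}q_{k-1}(z)\bigr).
\]
Let $\beta_1=\delta$ and $\beta_{j+1}=2\beta_j^2$. This sequence decreases, its sum is at most $2\delta$, and $\beta_k\le2^{-2^k}$. On the box $\prod_j[0,\beta_j]$, \eqref{eq-triangular} gives
\[
0\le q_j(z)\le\beta_j^2+r\delta\beta_{j+1}\le\beta_{j+1}\qquad(j<k).
\]
Hence $\Phi_e$ maps the box into itself. It is a contraction there in the maximum norm, with factor $1/4$. Let $z^e$ be its fixed point.

Both maps are monotone on the box, and $\Phi_0\le\Phi_1$, so iterating from $0$ shows that $z^0\le z^1$. We have $z^0_k=0$, and $z^1_k>0$ because $z^1_{j+1}\ge(z^1_j)^2$. Furthermore,
\[
\|z^1-z^0\|_\infty\le\beta_k+\tfrac14\|z^1-z^0\|_\infty,
\]
so $\|z^1-z^0\|_\infty\le2\beta_k$. The coordinates of $z^0+z^1$ sum to at most $4\delta\le1/4$. Therefore
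\begin{equation}\label{eq-gap}
0<\Delta:=2\|z^1\|^2-2\|z^0\|^2\le\beta_k\le2^{-2^k}.
\end{equation}

\medskip\noindent{\em The two programs.}
Consider the semidefinite program, in the variable $W\in\sym{2r}$,
\begin{equation}\tag{$P_e$}
\min\ \tr W\quad\text{subject to \eqref{eq-lmi}, with }\ z=\bigl(\delta,\ \omega_1W[1],\ \dots,\ \omega_{k-1}W[k-1]\bigr).
\end{equation}
We claim that its optimal value is $2\|z^e\|^2$. The matrix $W=G(z^e)^TG(z^e)$ is feasible, and has this trace.

For the lower bound, consider the linear equations
\begin{equation}\label{eq-nu}
\nu_{i-1}=4z^e_i+\sum_{j<k}\nu_j\,\omega_j\,\frac{\partial q_j}{\partial z_i}(z^e)\qquad(i=2,\dots,k).
\end{equation}
By the bound on the Jacobian, they have a solution with $\|\nu\|_\infty\le16\delta/3\le2/r$. Put $\mu_j=\omega_j\nu_j$ for $j<k$, and $\mu_k=0$. For any feasible $W$, Proposition \ref{prop-mult} gives
\[
\tr W=\tr W+\sum_j\mu_jW[j]-\sum_{j<k}\nu_jz_{j+1}\ \ge\ Q_\mu(z)-\sum_{j<k}\nu_jz_{j+1}.
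\]
The right side is convex in $z$. By \eqref{eq-nu}, its partial derivatives in $z_2,\dots,z_k$ vanish at $z^e$. Since $z_1=z^e_1=\delta$, it is at least its value at $z^e$, which is $2\|z^e\|^2$. This proves the claim.

\medskip\noindent{\em The comparison.}
The dual of $(P_1)$ has a variable $Z\in\psd{4r}$, with blocks $Z_{11},Z_{12},Z_{22}$ of order $2r$. Define $\zeta_j$ by $G(z)\bullet Z_{12}=\sum_j\zeta_jz_j$, so that each $\zeta_j$ is a sum of two entries of $Z_{12}$. The dual equations say that $Z_{22}[j]=-\zeta_{j+1}$ for $j<k$, and that $Z_{22}$ agrees with $I$ outside these entries and their mirror images. The dual objective is
\[
D(Z)=-\tr Z_{11}-2\delta\zeta_1 .
\]
Thus the dual constraints form an LMI in $Z_{11}$ and $Z_{12}$, with coefficients $0,\pm1$. It has the strictly feasible point $Z=I$. Both programs $(P_e)$ are strictly feasible as well, since we can take $W$ to be a large multiple of $I$. By strong duality, the supremum of $D(Z)$ is $2\|z^1\|^2$.

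Our LMI consists of the constraint of $(P_0)$, the constraint of the dual of $(P_1)$, and
\[
\begin{pmatrix}D(Z)-\tr W&1\\1&\xi\end{pmatrix}\succeq0,
\]
where $\xi$ is a new variable. Its order is $8r+2$. After multiplication by $8r$, its entries are integers of absolute value at most $8r$.

Subject to the first two constraints, the supremum of $D(Z)-\tr W$ is $\Delta$, and it is approached by strictly feasible pairs $(W,Z)$. Since $\Delta>0$, a large $\xi$ makes the whole LMI strictly feasible. By \eqref{eq-gap}, every solution has $\xi\ge1/\Delta\ge2^{2^k}$. \qed

\medskip
The proof shows that one LMI of order $O(r)$ can solve a coupled system of $r^2$ quadratic equations. We see no way to break such a system into a short sequence of univariate ones, and so we expect that the limitation in Remark \ref{rem-sqrt} can be removed.

\begin{Conjecture}
Problem {\rm(F)} has no polynomial algorithm in the real number model, even if the real roots of a univariate polynomial can be found at a cost polynomial in its degree.
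\end{Conjecture}

\end{document}
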